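\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{num}[theorem]{}

\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Wild Manifolds with Boundary and an Approximation Theorem in Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that every codimension two topological embedding of a compact, connected, oriented PL manifold with nonempty boundary into an oriented PL manifold is a uniform limit of PL embeddings. It is a limit of locally flat PL embeddings exactly when a normal invariant vanishes. Approximation theorems in this codimension were known for surfaces with boundary and for cells (both are due to Venema), and they fail for closed manifolds. The proof uses controlled surgery in the complement of the embedding.
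\end{abstract}

\section{Introduction}

Let $Q$ be a compact piecewise linear (PL) manifold of dimension $m$, and let $M$ be a PL manifold of dimension $n$ without boundary. A topological embedding
\[
f\colon Q\longrightarrow M
\]
may be wild at every point. The \emph{approximation problem} asks whether it is nevertheless a uniform limit of PL embeddings. The answer is yes when $n-m\ge 3$, by work of \v Cernavski\u\i\ and Miller \cite{Ce,Mi}. In codimension one there are locally flat approximations, by theorems of Bing, of Ancel and Cannon, and of Ancel \cite{Bi,AC,An}. See \cite{DV} for an account of this theory.

Codimension two is exceptional. Giffen, Eaton--Pixley--Venema and Matsumoto found wild embeddings of closed manifolds, in even dimensions, that have no PL approximations; see \cite{Ma} and \cite[Chapter 6]{DV}, and see \cite{HP} for later examples and a summary of the problem. In the positive direction, Venema proved that locally flat PL approximations exist when $Q$ is a connected surface with nonempty boundary \cite{V81}, and when $Q$ is a cell of any dimension \cite{V87}. We know of no positive result for other manifolds of dimension three or more.

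This paper settles the problem for all orientable manifolds with boundary. To describe when the approximations can be taken locally flat, we attach to $f$ a \emph{normal invariant}
\[
\eta(f)\in[Q,G/\PL].
\]
It extends to wild embeddings the invariant that Cappell and Shaneson \cite{CS76} defined for PL embeddings.

\begin{theorem}\label{thm-main}
Let $Q$ be a compact, connected, oriented PL manifold of dimension $m\ge3$ with nonempty boundary. Let $M$ be an oriented PL manifold of dimension $m+2$ without boundary, and let $f\colon Q\to M$ be a topological embedding. Then
\begin{enumerate}[\rm (i)]
\item $f$ is a uniform limit of PL embeddings; and
\item $f$ is a uniform limit of locally flat PL embeddings if and only if $\eta(f)=0$.
\end{enumerate}
\end{theorem}

A few comments are in order. When $Q$ is a cell the group $[Q,G/\PL]$ is trivial, and we recover the theorem of \cite{V87} in dimensions $n\ge5$, by a different argument. For a connected, closed, oriented manifold, the theorem shows that the obstruction to approximation disappears once an arbitrarily small ball is deleted.

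Our method is to build an abstract manifold that contains $Q$ as a PL submanifold, and then to turn it into $M$ by surgery in the complement of $Q$, following the approach of Cappell and Shaneson to PL embeddings \cite{CS74,CS76}. There are two difficulties. First, a wild manifold need not have neighborhoods of the right homotopy type, so there is no evident finite complex to serve as a target for surgery. Each attempt to kill superfluous homology creates more of it in a larger neighborhood. We build a target by spreading this regress along a mapping telescope that ends at $\partial Q$. Second, in even dimensions there is a homology surgery obstruction, and we carry it to $\partial Q$ by an Eilenberg swindle. The idea of using many nested neighborhoods while working toward a free face goes back to Miller and Venema \cite{Mi,V87}.

Section~\ref{sec-prelim} collects the facts that we need, and states a surgery theorem. In Section~\ref{sec-proof} we deduce Theorem~\ref{thm-main} from it. The surgery theorem is proved in Sections~\ref{sec-target} and~\ref{sec-middle}, which deal with the two difficulties in turn.

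\section{Thickenings and Controlled Surgery}\label{sec-prelim}

From now on $Q$, $M$ and $f$ are as in Theorem~\ref{thm-main}, $n=m+2$, and $k=\lfloor n/2\rfloor\ge2$. Replacing $M$ by the double of a compact neighborhood of $f(Q)$, we assume that $M$ is closed, and we fix a metric on it. We write $Q^\circ$ for the interior of $Q$, and put
\[
M^\circ=M\setminus f(\partial Q),\qquad F=f(Q^\circ).
\]

\begin{num}\label{num-thick}
A \emph{thickening} of $Q$ is an oriented PL $n$-manifold $R$ that contains $Q$ as a proper PL submanifold, not necessarily locally flat, and is a regular neighborhood of it. Let $\dot R$ be the closure of the complement in $\partial R$ of a regular neighborhood of $\partial Q$. The class dual to $Q$ restricts to a class $\chi(R)\in H^2(Q)$. If $\xi$ is the oriented plane bundle with this Euler class, there is a degree one map
\[
c\colon (R,\dot R)\longrightarrow(D\xi,S\xi)
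\]
that is the identity on $Q$ and satisfies $c^{-1}(Q)=Q$. Since $R\to D\xi$ is a homotopy equivalence, $c$ is a normal map. Its class in $[D\xi,G/\PL]=[Q,G/\PL]$ is denoted $\eta(R)$. If $Q$ is locally flat, then $R$ is a disc bundle \cite{W67} and $\eta(R)=0$.

The dual cells of a triangulation divide $R$ into contractible blocks over the dual cells of $Q$. The corresponding blocks of $\dot R$ are knot exteriors. Each has the homology of a circle, and its fundamental group is normally generated by a meridian. We may take $c$ to respect the blocks, and then $\dot R\to S\xi$ is a homology equivalence on each of them.

\begin{theorem*}[Cappell and Shaneson \cite{CS76}]
For every $\chi\in H^2(Q)$ and $\eta\in[Q,G/\PL]$ there is a thickening $R$ with $\chi(R)=\chi$ and $\eta(R)=\eta$.
\end{theorem*}

In their language, the map $BSRN_2\to BSO_2\times G/\PL$ has a section. One can apply this to the double of $Q$ and then restrict.
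\end{num}

\begin{num}\label{num-invariants}
We now define these invariants for $f$. Choose a neighborhood $U$ of $F$ in $M^\circ$ and a map $r\colon U\to Q^\circ$ with $rf=\mathrm{id}$. Let $u\in H^2(U,U\setminus F)$ be Alexander dual to the fundamental class of $Q^\circ$. Put $\chi(f)=f^*u$, and let $\xi$ be the plane bundle with this Euler class.

After shrinking $U$, the inclusion $U\to M$ is homotopic rel $F$ to $fr$, and $u$ maps to $r^*\chi(f)$ in $H^2(U)$. So $u$ is the relative Euler class of a section $c$ of $r^*\xi$ that vanishes exactly on $F$. Multiply $c$ by a large function and make it transverse to $S\xi$. Then $N=c^{-1}(D\xi)$ is a manifold lying in any prescribed neighborhood of $F$, and
\begin{equation}\label{eq-N}
(N,\dot N)\longrightarrow (D\xi,S\xi)|_{Q^\circ}
\end{equation}
is a proper map of degree one. The homotopy from the inclusion to $fr$ makes it a normal map. Its class $\eta(f)\in[Q,G/\PL]$ is independent of the choices, and for a PL embedding it is the invariant of a regular neighborhood.

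The invariants are locally constant in $f$. Indeed, if $g$ is close to $f$, then on a fixed compact core of $Q$ it is homotopic to $f$ inside $N$. There $c$ can be altered rel $\dot N$ so as to vanish exactly on the image of $g$.
\end{num}

\begin{num}\label{num-small}
It is convenient to express control by means of sequences. All spaces, maps and chains below depend on an index $\nu=1,2,\dots$, which we suppress. A \emph{complex over $M$} is a sequence of finite CW complexes $X$ with maps $h\colon X\to M$. A family of subsets, chains, maps or homotopy tracks is \emph{small} if the diameters of the images in $M$ tend to zero uniformly. Cells are always assumed to be small.

A family is \emph{near} a closed set $P\subseteq M$ if its images lie in neighborhoods that shrink to $P$. An assertion holds \emph{away from} $P$ if it holds for small objects that stay at a positive distance from $P$. We adopt the following convention:
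\begin{center}
\emph{Every assertion is made away from $f(\partial Q)$.}
\end{center}
We shall often use a diagonal argument. Suppose that a construction can be made for each fixed integer $L$, outside the $1/L$-neighborhood of $f(\partial Q)$, with errors that tend to zero with $1/L$. Then letting $L$ grow slowly with $\nu$ gives a small construction.
\end{num}

\begin{num}\label{num-chains}
Consider finitely generated free abelian groups whose basis elements are located at points of $M$. We call them \emph{modules}. They form an additive category whose morphisms are small matrices, two being identified if they agree away from $f(\partial Q)$. Equivalences of chain complexes will refer to this category. Examples are the cellular complexes $C(X,X')$ and the \emph{kernel complex} $K(X)$, which is the desuspended mapping cone of $C(X)\to C(M)$.

A complex is \emph{$d$-acyclic} if its small cycles of degree at most $d$ bound small chains. Working one basis element at a time, one then obtains a chain contraction $s$ in those degrees. The cycles $e-s\partial e$, for basis elements $e$ of degree $d+1$, form a small family that generates all small $(d{+}1)$-cycles.

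Suppose that a bounded complex has a contraction in degrees below $d$, and that its dual has one in degrees above $d$. The usual trading of basis elements, from below and from above, reduces it to a split injection from degree $d+1$ to degree $d$. So after adding a module in degree $d$, it is equivalent to a module in degree $d$. If the complex is located near a closed set, then so are these modules.
\end{num}

\begin{num}\label{num-surgery}
We call a complex $X$ over $M$ \emph{$d$-connected} if $K(X)$ is $d$-acyclic and, when $d\ge1$, small loops in $X$ bound small discs. We use the controlled Hurewicz theorem \cite[Section 5]{Qu}: if $X$ is $(d{-}1)$-connected and $d\ge2$, then every small $d$-cycle is homologous to a small sphere by a small homology, and a small $d$-sphere that bounds a small chain bounds a small disc.

The elementary operations of surgery \cite{W99} are local, and so apply to small spheres; compare \cite[Sections 5--7]{FP}. We use the following facts.
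\begin{enumerate}[\rm (a)]
\item Let $X\to M$ be a normal map and $V\subseteq X$ a submanifold of codimension zero. Let $V'$ be a complex over $M$ obtained from $V$ by attaching cells of dimension at most $k$. By general position these cells can be realized as handles of a normal cobordism, attached in the interior of $V$. The trace on $V$ has a small homotopy equivalence to $V'$, and it is obtained from its other end by attaching cells of dimension greater than $k$.
\item For a cobordism $W$ between $M$ and $X$, duality gives an equivalence $C(W,X)^{n+1-*}\simeq C(W,M)$.
\item If $n=2k\ge6$, a small $k$-sphere in $X$ can be approximated by framed immersions, in a regular homotopy class determined by the normal data. Pairs of double points of opposite sign whose Whitney circles bound small discs in $V$ can be removed by small regular homotopies in $V$.
\end{enumerate}
We also need the thin $h$-cobordism theorem. Combined with the Hurewicz theorem, it reads as follows.

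\begin{theorem*}[{Quinn \cite[Theorem 2.7]{Qu}}]
Let $W$ be a PL cobordism over $M$, of dimension at least six, from the identity of $M$ to $h\colon X\to M$. Suppose that $W$ and $X$ are $1$-connected and that $C(W,M)$ is contractible. Then over any compact subset of $M^\circ$, for large $\nu$, the cobordism has a PL product structure with small tracks.
\end{theorem*}
\end{num}

\begin{num}
Fix a thickening $R$ with $\chi(R)=\chi(f)$. We shall replace it by a sequence of regular neighborhoods of $Q$ with small blocks, and keep the same notation.

\begin{definition*}
A \emph{model} consists of
\begin{enumerate}[\rm (a)]
\item a PL normal cobordism $W$ over $M$, from the identity to a normal map $h\colon X\to M$;
\item a PL embedding in $X$ of the part of $R$ that lies over the complement of a shrinking collar of $\partial Q$, such that $h|_R$ is the projection to $Q$ followed by $f$; we write $X=V\cup R$, where $V$ is the closure of the complement;
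\item a map $\alpha$ to $S\xi$, defined on the part of $V$ over a neighborhood of $F$, which equals $c$ on $\dot R$, and whose projection to $Q$ differs from $rh$ by a small amount.
\end{enumerate}
Let $Z$ be closed, with $\partial Q\subseteq Z\subseteq Q$. The model is \emph{supported on $Z$} if $C(W,M)$ is equivalent to a complex located near $f(Z)$, and $W$ and $X$ are $1$-connected away from $f(Z)$.
\end{definition*}

The map $\alpha$ records linking with $Q$. It extends over any small cell of dimension other than two. By duality, if the model is supported on $Z$, then $C(W,X)$ and $K(X)$ are also equivalent to complexes located near $f(Z)$.

The main work of the paper lies in the following result.

\begin{theorem}\label{thm-surgery}
If there is a model supported on $Q$, then there is a model supported on $\partial Q$.
\end{theorem}
\end{num}

\section{Proof of the Approximation Theorem}\label{sec-proof}

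We now assume Theorem~\ref{thm-surgery} and prove Theorem~\ref{thm-main}.

\begin{lemma}\label{lem-initial}
If $\chi(R)=\chi(f)$ and $\eta(R)=\eta(f)$, then there is a model supported on $Q$.
\end{lemma}

\begin{proof}
Choose the manifolds $N$ of Paragraph~\ref{num-invariants} in neighborhoods that shrink to $F$, and restrict everything to the complement of a shrinking collar of $\partial Q$. Since the normal invariants agree, there is a normal cobordism of pairs
\[
(P,\dot P)\longrightarrow(D\xi,S\xi)
\]
from \eqref{eq-N} to $(R,\dot R)\to(D\xi,S\xi)$. Glue $P$ to $M\times[0,1]$ along $N\times\{1\}$. Map $P$ to $M$ by the composition
\[
P\longrightarrow D\xi\longrightarrow Q\stackrel f\longrightarrow M,
\]
corrected on a collar of $N$ by the small homotopy from the inclusion to $fr$. The result is a normal cobordism $W$. Away from $f(\partial Q)$ its upper end is
\[
X=(M\setminus\operatorname{int}N)\cup\dot P\cup R .
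\]
The given maps to $S\xi$ on $U\setminus \operatorname{int}N$, on $\dot P$ and on $R\setminus Q$ fit together to define $\alpha$, and we may then replace $R$ by a thin regular neighborhood of $Q$. The model is supported on $Q$ because $P$ lies near $f(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By the theorem of Cappell and Shaneson there is a thickening $R$ with the same invariants as $f$. If $\eta(f)=0$, take $R=D\xi$. Lemma~\ref{lem-initial} and Theorem~\ref{thm-surgery} give a model supported on $\partial Q$. In view of the convention in Paragraph~\ref{num-small}, this cobordism satisfies the hypotheses of the thin $h$-cobordism theorem.

Let $Q_0\subseteq Q^\circ$ be the complement of a thin open collar of $\partial Q$. The product structure over a compact neighborhood of $f(Q_0)$ gives PL embeddings in $M$ of a neighborhood of $Q_0$ in $X$. Their distance from $h$ tends to zero, so their restrictions to $Q_0$ converge to $f|_{Q_0}$. They are locally flat if $R=D\xi$. Composing with a PL homeomorphism $Q\to Q_0$ close to the identity proves (i) and the sufficiency in (ii).

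For the necessity, recall that $\eta$ is locally constant and vanishes on locally flat PL embeddings.
\end{proof}

We end this section by examining the hypotheses. The examples of \cite{Ma} show that the boundary cannot be dispensed with.

The condition in (ii) is not automatic. Attach a $0$-framed $2$-handle to the $4$-ball along a knot, and let $\Sigma$ be the PL sphere formed by the core of the handle and the cone on the knot. Its normal invariant in $[S^2,G/\PL]=\Z/2$ is the Arf invariant of the knot. If $M$ is the product of the interior of this $4$-manifold with $\R^{m-2}$, and the knot is a trefoil, then $\Sigma\times D^{m-2}\subseteq M$ has no locally flat PL approximations.

The case $m=2$, which we have excluded, is covered by \cite{V81}. We have not treated nonorientable manifolds.

\section{A Homotopy Model for the Complement}\label{sec-target}

In this section we do surgery on $V$ below the middle dimension. Most of the effort goes into constructing a target.

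Fix a model and put $B=S\xi$. Let $V_0$ be the union of $V$ and the mapping cylinder of $c\colon\dot R\to B$. An \emph{enlargement} is a complex $Y$ over $M$, obtained from $V_0$ by attaching cells near $F$, together with an extension of $\alpha$ that is the identity on $B$. We put
\[
\overline Y=Y\cup_B D\xi .
\]
By the description of the blocks in Paragraph~\ref{num-thick}, the spaces $\overline Y$ and $Y\cup R$ have equivalent kernel complexes and the same connectivity. For the same reason, attaching the part of the mapping cylinder over any subcomplex of blocks changes neither the kernel complex nor the connectivity of a space containing $R$.

Since $f$ is an embedding, small cycles and small loops in $D\xi$ bound small chains and small discs. So if $\overline Y$ is $d$-connected, then small cycles of $C(Y,B)$ that lie near $F$ and have degree at most $d$ bound small chains.

\subsection{Nested Pieces}

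Let $\tau\subseteq Q^\circ$ be compact. A \emph{piece} is a complex $A\supseteq B$, with a map to $Y$ extending the identity of $B$, whose cells outside $B$ lie near $f(\tau)$. The dimension, the skeleta and the chain complex $C(A)$ of a piece are taken relative to $B$.

\begin{lemma}\label{lem-layers}
Let $j\ge2$, suppose that $\overline Y$ is $(j{-}1)$-connected, and let $A_0$ be a piece of dimension less than $j$. There are pieces $A_0\subseteq A_1\subseteq A_2\subseteq\cdots$ of dimension at most $j$ such that, for each $i$,
\begin{enumerate}[\rm (i)]
\item $C(A_i)\to C(A_{i+1})$ is null-homotopic by a small chain homotopy; and
\item small loops in $A_i$ bound small discs in $A_{i+1}\cup D\xi$.
\end{enumerate}
\end{lemma}

The point is that we make no assumption on the $j$-dimensional homology of $\overline Y$, so the pieces must not acquire any $j$-cycles.

\begin{proof}
Call a piece $A$ of dimension at most $j$ \emph{reduced} if some of its $(j{-}1)$-cells are marked, in such a way that the component of the boundary map from the $j$-cells to the marked cells has a small inverse. Then $C(A)$ is equivalent to the subcomplex $C'$ spanned by the unmarked cells of dimension less than $j$. The piece $A_0$ is reduced, with no marked cells. Given a reduced piece $A$, we shall construct the next one.

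Passing to a mapping cylinder, regard $A$ as a subcomplex of $Y$. The inclusion $C'\to C(Y,B)$ has a small null-homotopy $s$. Let $A'$ be the union of $A$ with all cells of $Y$ of dimension less than $j$ in a sufficiently large, but shrinking, neighborhood of $f(\tau)$.

For each $(j{-}2)$-cell $e$ of $A$, represent the chain $s(e)$ by a small disc in $A'$ with boundary in the $(j{-}2)$-skeleton. (If $j=2$, choose $s(e)$ to be a path from $B$ to the vertex $e$.) Attach a new $(j{-}1)$-cell $t(e)$ along the boundary of this disc, and map it to $Y$ by the disc. The cell and the disc together form a sphere that represents $s(e)-t(e)$ and is null-homotopic in $Y$.

Now let $e$ be an unmarked $(j{-}1)$-cell of $A$. Represent $s(e)$ by a small disc in $Y$ with boundary in the $(j{-}1)$-skeleton of $A'$. The boundary represents $e-s\partial e$. Adding the spheres just described, we obtain a small sphere that represents $e-t\partial e$ and bounds a small disc in $Y$. Attach a $j$-cell $t(e)$ along it, and map the cell to $Y$ by that disc.

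Call the result $A^+$, and mark all the $(j{-}1)$-cells of $A$. The boundary map to the marked cells is block triangular with invertible diagonal blocks, so $A^+$ is reduced. The map equal to $s$ in degrees below $j-2$, and to $t$ in degrees $j-2$ and $j-1$, is a null-homotopy of $C'\to C(A^+)$. This proves (i).

If $j\ge3$, then (ii) holds because $A'$ contains the $2$-skeleton of a large enough part of $Y$. If $j=2$, we choose the $2$-cells with more care. An unmarked edge $e$, the paths $s(\partial e)$ and a small path in $B$ form a loop. This loop bounds a small disc in $\overline Y$, so in $Y$ it is a product of conjugates of fibers of $B$. We attach $t(e)$ along this relation, using the edges $t(\partial e)$ in place of the paths $s(\partial e)$. Its boundary is still $e-t\partial e$. In $A^+\cup D\xi$ the edge $e$ is now homotopic to the path that runs along the edges $t(\partial e)$ and through $B$. By induction, the marked edges of $A$ are homotopic in $A\cup D\xi$ to paths in $B$ and the unmarked edges. So every small loop of $A$ can be pushed into $D\xi$, where it contracts.
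\end{proof}

\subsection{The Telescope}

Let $\sigma_t\colon Q\to Q$, for $0\le t\le 1$, be a homotopy with
\[
\sigma_0=\mathrm{id},\qquad \sigma_1(\tau)\subseteq\partial Q .
\]
Cover it by bundle maps of $B$, also denoted $\sigma_t$. For a point $a$ of a piece, put $\pi(a)=rh(a)$.

\begin{lemma}\label{lem-telescope}
In the situation of Lemma~\ref{lem-layers} there are enlargements $Y\subseteq Y_1\subseteq Y_2$ with the following properties. The new cells lie near $f(\bigcup_t\sigma_t(\tau))$, the complexes $C(Y_1,Y)$ and $C(Y_2,Y_1)$ are contractible, and $\overline{Y_1}$ and $\overline{Y_2}$ are $1$-connected. Moreover:
\begin{enumerate}[\rm (i)]
\item The cells of $(Y_1,Y)$ have dimension at most $j+1$. For some $L$ tending to infinity with $\nu$, the map $A_0\to Y$ extends to a map $A_0\times[0,L]\to Y_1$ that places $(a,t)$ over $f\sigma_{t/L}\pi(a)$, up to a small error.
\item In $Y_2$ the map $A_0\to Y$ is homotopic rel $B$ to $\alpha\colon A_0\to B$ by a small homotopy.
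\end{enumerate}
\end{lemma}

\begin{proof}
We work with a fixed $L$. The errors will tend to zero with $1/L$, and the diagonal argument then applies. Form the telescope
\[
T=(A_{2L}\times\{0\})\ \cup\ \bigcup_{s=1}^{L}A_{2L-s}\times[s-1,s].
\]
Attach it to $Y$ by the given map on $A_{2L}\times\{0\}$ and by $(b,t)\mapsto\sigma_{t/L}(b)$ on $B\times[0,L]$. Call the result $Y_1$. Map $T$ to $M$ by $(a,t)\mapsto f\sigma_{t/L}\pi(a)$, with a small correction near $t=0$, and extend $\alpha$ by
\begin{equation}\label{eq-alpha}
\alpha(a,t)=\sigma_{t/L}\,\alpha(a).
\end{equation}

The complex $C(Y_1,Y)$ is the mapping cone of the endomorphism $1-\iota$ of
\[
\bigoplus_{s=1}^L C(A_{2L-s}),
\]
where $\iota$ includes each summand in the preceding one and is zero on the first. By Lemma~\ref{lem-layers}(i), $\iota$ is null-homotopic by a homotopy that changes $s$ by one. Hence the cone has a contraction that changes $s$ by a bounded amount, and its size tends to zero with $1/L$.

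Each vertex of $T$ is joined to $B$ by a small path in the preceding level. So a small loop in $\overline{Y_1}$ is a product of small loops in $\overline Y$ and small loops that each meet only boundedly many consecutive levels of $T$. Push each of the latter back one level further than it reaches. It contracts there by Lemma~\ref{lem-layers}(ii), or else it reaches $\overline Y$ and contracts in $\overline Y$. This proves the assertions about $Y_1$.

The telescope $T$ contains a second telescope, in which the pieces increase:
\[
T'=\bigcup_{s=0}^{L-1}A_s\times[s,s+1]\ \cup\ (A_L\times\{L\}).
\]
Let $Y_2$ be obtained by attaching to $Y_1$ the mapping cylinder, rel $B$, of the map $T'\to B$ given by \eqref{eq-alpha}. Then $\alpha$ extends over $Y_2$, and (ii) holds.

The complex $C(Y_2,Y_1)$ is the suspension of the chain complex of $T'$ relative to $B\times[0,L]$. The cells of $A_L\times\{L\}$ lie near $f(\partial Q)$, and so may be ignored. What remains is the cone of $1-\iota$ on $\bigoplus_{s<L}C(A_s)$, where now $\iota$ includes each summand in the following one. It is contractible as before. Finally, every vertex of $T'$ below the last level is joined to $B$ by a small path in $T'$, so the mapping cylinder introduces no new small loops.
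\end{proof}

\subsection{Surgery Below the Middle Dimension}

Call a subpolyhedron $Z\subseteq Q$ \emph{admissible} if it contains $\partial Q$ and each of its components meets $\partial Q$. Any subset $\tau$ of a simplex of $Z$ can then be deformed within $Z$ to a point of $\partial Q$. Such a deformation extends to a homotopy $\sigma_t$ of the identity of $Q$.

\begin{proposition}\label{prop-target}
Suppose that the model is supported on an admissible set $Z$. There is a complex $\widehat V$, obtained from $V$ by attaching cells near $f(Z)$, such that $\alpha$ extends over $\widehat V$ and $\widehat V\cup R$ is $k$-connected.
\end{proposition}

\begin{proof}
We first construct an enlargement $Y$ with $\overline Y$ $k$-connected, by attaching cells to $V_0$ near $f(Z)$.

Attach edges to make $\overline Y$ $0$-connected. Every small loop is then a product of conjugates of members of one small family of loops, and the members away from $f(Z)$ already contract. Push the others into $Y$. Multiply each by a power of a nearby fiber of $B$, so that $\alpha$ is null-homotopic on it, and attach $2$-cells along the results. Now $\overline Y$ is $1$-connected.

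Suppose that $\overline Y$ is $(j{-}1)$-connected, with $2\le j\le k$. By Paragraph~\ref{num-chains} the small $j$-cycles are generated, modulo boundaries, by a small family near $f(Z)$. By the diagonal argument it is enough to kill those members that lie outside a fixed neighborhood of $f(\partial Q)$. Divide them into finitely many subfamilies, each near $f(\tau)$ for a compact subset $\tau\subseteq Q^\circ$ of a simplex of $Z$. We treat the subfamilies in turn.

Regarded as cycles of $C(Y,B)$, the members of a subfamily are carried by a subcomplex that is a piece of dimension $j$. Let $A_0$ be its $(j{-}1)$-skeleton, and apply Lemma~\ref{lem-telescope}, with $\sigma_t(\tau)\subseteq Z$. This changes neither the kernel complex nor the connectivity. For each $j$-cell $e$ of the piece, the cell $e$, the homotopy of Lemma~\ref{lem-telescope}(ii) on $\partial e$, and the disc $\alpha(e)\subseteq B$ form a small sphere $S_e$ in $Y_2$. Attach a $(j{+}1)$-cell along each $S_e$.

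A relative cycle $\sum n_e e$ equals $\sum n_eS_e$ modulo $B$, because the contributions of the homotopy cancel. So the cycles of the subfamily now bound small chains, and no new classes have been created in degrees at most $j$. This completes the induction.

Apart from the mapping cylinder in $V_0$, all the cells that we have attached lie near $f(Z)$. Let $\widehat V$ be obtained by retaining only the part of that cylinder over a shrinking neighborhood of $Z$, large enough to carry the attaching maps. As observed at the beginning of this section, $\widehat V\cup R$ is still $k$-connected.
\end{proof}

\begin{proposition}\label{prop-below}
A model supported on an admissible set $Z$ can be changed, by surgery in $V$, to a model supported on $Z$ in which $X$ is $(k{-}1)$-connected and
\begin{equation}\label{eq-spherical}
\text{every small $k$-cycle in $X$ is homologous to a small sphere in $V$,}
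\end{equation}
by a small homology.
\end{proposition}

\begin{proof}
Realize the cells of $(\widehat V,V)$ of dimension at most $k$ as handles, as in Paragraph~\ref{num-surgery}(a), and add them to $W$. They lie near $f(Z)$, and $\alpha$ extends over them, so we obtain a model $X'=V'\cup R$ supported on $Z$.

Up to small homotopy equivalence, $\widehat V$ is obtained from $V'$ by attaching cells of dimension greater than $k$. Hence $X'$ is $(k{-}1)$-connected. A small $k$-cycle in $X'$ bounds a small chain in $\widehat V\cup R$, so it is homologous in $X'$ to a combination of the attaching spheres of nearby $(k{+}1)$-cells. These spheres lie in $V'$, and they can be joined by small arcs in $V'$ because $Q$ has codimension two.
\end{proof}

\section{Surgery in the Middle Dimension}\label{sec-middle}

We can now prove Theorem~\ref{thm-surgery}. The odd-dimensional case takes one step, while the even-dimensional case proceeds one simplex of $Q$ at a time.

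\subsection{Preparing the Cobordism}

\begin{lemma}\label{lem-prepare}
A model supported on an admissible set $Z$ can be replaced by one, supported on $Z$, in which $X$ and $W$ are $(k{-}1)$-connected, \eqref{eq-spherical} holds, and $C(W,X)$ is equivalent to a module $E$ in degree $k+1$ located near $f(Z)$. If $n$ is odd, $W$ may be taken to be $k$-connected.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop-below}. By surgery below the middle dimension in the interior of $W$, near $f(Z)$, make $W$ $k$-connected if $n=2k+1$, and $(k{-}1)$-connected if $n=2k$. By duality, in both cases the dual of $C(W,X)$ has a contraction in degrees above $k+1$.

If $n$ is odd, $C(W,X)$ is already $k$-acyclic. If $n$ is even, it is $(k{-}1)$-acyclic, and its $k$-cycles are generated by small framed embedded spheres in $W$ near $f(Z)$. Join these spheres to $V$ by tubes and subtract the resulting handles. This makes $C(W,X)$ $k$-acyclic and leaves $W$ $(k{-}1)$-connected. It changes $V$ by connected sums with $S^k\times S^k$, which preserves \eqref{eq-spherical}.

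By Paragraph~\ref{num-chains}, the complex $C(W,X)$ is equivalent to a module in degree $k+1$ after adding another such module. We realize the addition by interior connected sums with $S^{k+1}\times S^{k+1}$ if $n$ is odd, and by boundary connected sums with $D^{k+1}\times S^k$ along $V$ if $n$ is even.
\end{proof}

\subsection{Odd Dimensions}

\begin{proof}[Proof of Theorem~\ref{thm-surgery} for $n=2k+1$]
Apply Lemma~\ref{lem-prepare} with $Z=Q$. The boundary of a basis element of $E$ is homologous to a small sphere in $V$, by \eqref{eq-spherical}. This sphere bounds a small disc in $W$. The disc differs from the basis element by a small $(k{+}1)$-cycle in $W$, which is spherical by the Hurewicz theorem. So the basis is represented by small maps
\[
(D^{k+1},S^k)\longrightarrow(W,V).
\]

Put these maps in general position, and remove their double points as in the proof of Wall's $\pi$-$\pi$ theorem \cite[Chapter 4]{W99}. That is, join a double point to the boundary along each of its two sheets, and join the two endpoints by a small arc in $V$. The resulting triangle bounds a small disc in $W$, which by general position is embedded and has its interior disjoint from the other discs. Push one sheet across it. The boundary spheres change only near the arc, so they stay in $V$.

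Subtract regular neighborhoods of the resulting disjoint embedded discs from $W$. We obtain a model $(W',X')$, since $X$ has been altered only by surgery on $k$-spheres in $V$. By excision $C(W',X')$ is contractible, and by duality so is $C(W',M)$. Both $W'$ and $X'$ are $1$-connected, as $k\ge2$. So the new model is supported on $\partial Q$.
\end{proof}

\subsection{Even Dimensions}

Let $n=2k\ge6$ and $\varepsilon=(-1)^k$. Order the $m$-simplices $\tau_1,\dots,\tau_p$ of a triangulation of $Q$ so that all the sets
\[
Z_l=\partial Q\cup\tau_1\cup\dots\cup\tau_l
\]
are admissible. This is possible because $Q$ is connected and $\partial Q$ is nonempty. We shall pass from a model supported on $Z_l$ to one supported on $Z_{l-1}$.

One preliminary remark is needed. In the first step, where $Z=Q$, the complex $\widehat V$ of Proposition~\ref{prop-target} contains the whole mapping cylinder of $\dot R\to B$. After the surgery of Proposition~\ref{prop-below} we therefore have, by general position, a small retraction
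\begin{equation}\label{eq-rho}
\rho\colon V\cup V_0^{(2)}\longrightarrow V
\end{equation}
that preserves $\alpha$ up to small homotopy. Such a retraction persists through all later surgeries in $V$, because a $2$-complex misses spheres of dimension at most $k$ in general position.

\begin{proof}[Proof of Theorem~\ref{thm-surgery} for $n=2k$]
Take a model supported on $Z_l$, and apply Lemma~\ref{lem-prepare}. Then $C(W,M)$ is equivalent to the dual module $E^*$ in degree $k$. The exact triangle
\[
C(W,X)[-1]\longrightarrow K(X)\longrightarrow C(W,M)
\]
identifies $K(X)$ with $E\oplus E^*$ in degree $k$. As in \cite[Lemma 5.7]{W99}, the integral intersection and self-intersection numbers vanish on $E$, and $E$ is paired with $E^*$ by duality. After adding elements of $E$ to the basis of $E^*$, we obtain a hyperbolic basis $\{a_i,b_i\}$ of $K(X)$, located near $f(Z_l)$. The $a_i$ map to zero in $C(W,M)$, and the $b_i$ map to a basis.

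Let $\tau$ be the part of $\tau_l$ outside a collar of $\partial Q$. Choose a set $S$ of indices located near $f(\tau)$, such that the other indices are located near $f(Z_{l-1})$ or near the image of the collar. By the diagonal argument, it is enough to eliminate the indices in $S$. Let $\sigma_t$ deform $\tau$ into $\partial Q$ within $Z_l$.

\medskip\noindent\emph{The intersection matrix.}
List the classes $b_i,a_i$ for $i\in S$ as $x_1,x_2,\dots$, with $b_i$ preceding $a_i$. By \eqref{eq-spherical} we may represent them by small framed immersed spheres in $V$, in general position. Form a graph $\Gamma$ with one vertex for each $i\in S$, serving as a base point for both $a_i$ and $b_i$, and one edge for each double point. Map $\Gamma$ to $V$ by running each edge along one sheet to the double point and back along the other.

For $p\le q$ let $\psi_{pq}$ be the signed sum of the edges that belong to double points between $x_p$ and $x_q$, and put $\psi_{pq}=0$ for $p>q$. With coefficients in the fundamental groupoid of $\Gamma$, the intersection and self-intersection numbers are
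\[
\lambda(x_p,x_q)=\psi_{pq}+\varepsilon\overline{\psi_{qp}},\qquad \mu(x_p)=\psi_{pp},
\]
where the bar reverses paths. Since the basis is hyperbolic, we may order the sheets at the self-intersection points so that
\begin{equation}\label{eq-augment}
\text{$\psi_{pq}$ has augmentation $\pm1$ if $(x_p,x_q)=(b_i,a_i)$, and $0$ otherwise.}
\end{equation}

\medskip\noindent\emph{Transporting the graph.}
Apply Lemma~\ref{lem-telescope}(i) with $j=2$, $Y=V_0$ and $A_0=B\sqcup\Gamma$. The new cells have dimension at most three. Composing their attaching maps with \eqref{eq-rho}, we may regard them as attached to $V$. Their relative chain complex is still contractible. Their union with $X$ is still $1$-connected, because $\rho$ extends to a small map from the $2$-skeleton of $\overline{V_0}$ to $X$.

Realize these cells as handles, attached away from the spheres $x_p$, and add them to $W$. This does not change $C(W,M)$, and $W$ and $X$ remain $1$-connected. By general position, the map $\Gamma\to V$ now extends to a map
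\[
\Gamma\times[0,L]\longrightarrow V
\]
that follows $\sigma_{t/L}$. In particular $\Gamma\times\{L\}$ lies near $f(\partial Q)$. Let $\psi^s$ be the copy of $\psi$ on $\Gamma\times\{s\}$.

\medskip\noindent\emph{The swindle.}
For each $p$ and each $s=1,\dots,L$, take the boundary connected sum of $W$ with $D^{k+1}\times S^k$, at the vertex of $\Gamma\times\{s\}$ that belongs to $x_p$. This produces framed spheres $u_p^s$ and $v_p^s$ in $V$, with $\lambda(v^s_p,u^s_p)=1$, of which $u_p^s$ bounds in $W$. The complex $C(W,M)$ is now equivalent to the module in degree $k$ with basis the $b_i$ and the $v_p^s$. By tubing along edges, form the framed immersed spheres
\[
x_p^s=u_p^s+\sum_q\psi^s_{pq}\,v_q^s,\qquad
y_p^s=u_p^s-\varepsilon\sum_q\overline{\psi^s_{qp}}\,v_q^s ,
\]
and put $x_p^0=x_p$. Direct calculation gives
\begin{gather*}
\lambda(x^s_p,x^s_q)=\psi^s_{pq}+\varepsilon\overline{\psi^s_{qp}}=-\lambda(y^s_p,y^s_q),\qquad
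\lambda(x^s_p,y^s_q)=0,\\
\mu(x_p^s)=\psi^s_{pp}=-\mu(y^s_p).
\end{gather*}
Tubing along the edges of $\Gamma\times[0,L]$ in the interval direction, we define
\[
g_p^s=x_p^{s-1}+y_p^s\qquad(s=1,\dots,L).
\]
In the fundamental groupoid of $\Gamma\times[0,L]$, all the intersection and self-intersection numbers of the spheres $g_p^s$ vanish. The cancellations involve only edge paths of bounded length, so the Whitney circles bound small discs in $V$. We may therefore make the $g^s_p$ into disjoint, small, framed embedded spheres in $V$. Do surgery on them, and add the trace to $W$. The result is a model $(W',X')$ in which $W'$ and $X'$ are $1$-connected.

It remains to compute $C(W',M)$, which is the mapping cone of the map that sends each $g_p^s$ to its class in $C(W,M)$. Let us index the spheres by $a_i$ and $b_i$ instead of $p$. By \eqref{eq-augment}, this map is
\[
g^s_{a_i}\longmapsto\pm v^s_{b_i},\qquad
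g^1_{b_i}\longmapsto b_i,\qquad
g^s_{b_i}\longmapsto\pm v^{s-1}_{a_i}\quad(s\ge2).
\]
So $C(W',M)$ is equivalent to the module spanned by the $b_i$ with $i\notin S$ and the $v^L_{a_i}$. The latter lie near $f(\partial Q)$. Letting the collar shrink, we obtain a model supported on $Z_{l-1}$.

After finitely many such steps we reach $Z_0=\partial Q$.
\end{proof}

\end{document}
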